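\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[No bigeodesics in any dimension]{No bigeodesics for directed first passage percolation with unbounded jumps in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{directed polymer, first passage percolation, bigeodesics, ground states, Burgers equation.}
\subjclass[2020]{Primary 60K35; secondary 60K37; 82D30}

\begin{abstract}
We consider a directed polymer in $\R^{1+d}$ at zero temperature. It pays a quadratic cost for its jumps and collects exponentially distributed rewards at the points of a Poisson process. We prove that, for every $d\ge1$, there is almost surely no doubly infinite geodesic. All directions are treated simultaneously and no unverified hypothesis is used. More precisely, the probability that some geodesic of duration $2n$ has position and velocity in given unit cubes at its middle time decays like a power of $n$. The proof first shows that the passage time fluctuates polynomially, and then counts geodesics by the BK inequality and Ramsey's theorem.
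\end{abstract}
\maketitle

\section{Introduction}
This paper is about the ground states of a directed polymer with unbounded jumps. In \cite{CFNY} such a polymer was related to a directed first passage percolation (FPP) on Poisson points. For that model Nakajima \cite{Nak} obtained (i) concentration of the passage time on the scale $n^{1/2+\delta}$; (ii) the same bound for the non-random fluctuation; (iii) a bound on the largest jump of an optimal path. The last result describes geodesics locally. The basic global question, attributed to Furstenberg in \cite{Kes}, is whether a geodesic can be infinite in both directions. Such a path is called a bigeodesic, and it is conjectured that there is none; see \cite{ADH}.

In the plane, bigeodesics with prescribed directions were excluded in various settings in \cite{LN,HN,DH}. The full conjecture was proved for exponential last passage percolation in \cite{BHS,BBS}, and a proof for planar lattice FPP has recently been announced in \cite{OAI}. In general dimension Alexander \cite{Ale23} obtained it under unverified hypotheses: curvature of the limit shape, power growth of the standard deviation, and exponential tails on the scale of the standard deviation. We are not aware of an unconditional result for a model of this kind beyond the plane. Here we prove one in every dimension.

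\subsection{Setting of models}
Fix $d\ge1$ and $\rho>0$. Let $\tau$ be either the counting measure on $\Z+\frac12$ or the Lebesgue measure on $\R$. Let $(\omega,Q)$ be the Poisson process on $\R\times\R^d\times(0,\infty)$ with intensity
\[\rho\,\tau(dt)\,dx\,e^{-w}dw,\]
and write $Q[\cdot]$ for the expectation. For $(t,x,w)\in\omega$ we call $(t,x)$ a \emph{site} and $w$ its \emph{reward}. The passage time of an absolutely continuous path $\gamma:[s,t]\to\R^d$ is
\[T(\gamma)=E(\gamma)-R(\gamma),\qquad E(\gamma)=\int_s^t|\dot\gamma(r)|^2dr,\]
where $|\cdot|$ is the Euclidean norm and $R(\gamma)$ is the total reward of the sites on the graph of $\gamma$. End times are integers unless the end points are sites. A \emph{geodesic} is a path minimizing $T$ between its end points, and $T(s,x;t,y)$ is the minimum from $(s,x)$ to $(t,y)$. A \emph{bigeodesic} is a path on $\R$ whose restriction to every $[-n,n]$ is a geodesic.

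For the counting measure, a jump from $x$ to $y$ between consecutive sections costs $|x-y|^2$. This is the FPP of \cite{CFNY,Nak} with $\alpha=2$ and the Euclidean norm, except that the sites attract the path instead of being compulsory. For the Lebesgue measure, $T$ is the action of the Burgers equation with Poisson forcing \cite{BCK}, in $d$ space dimensions and with exponential weights. Bigeodesics are its global minimizers.

Put $T_n=T(0,0;n,0)$ and let $\mu=\lim Q[T_n]/n$ be the time constant. We measure fluctuations by
\[a_n=Q[|T_n-n\mu|],\qquad A_n=\max_{m\le n}a_m,\qquad \chi=\limsup_{n\to\infty}\frac{\log A_n}{\log n}.\]

\subsection{Main results}
All results hold for every $d\ge1$, every $\rho>0$ and both choices of $\tau$.

\begin{thm}\label{thm1}
Almost surely there is no bigeodesic.
\end{thm}

The next result is a quantitative version. Geodesics are polygonal and turn only at sites, so we may define
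\[h_n=Q\big(\text{some geodesic $\gamma$ on $[-n,n]$ has }(\gamma(0),\dot\gamma(0))\in[0,1]^{2d}\big).\]
There is no restriction on the end points of $\gamma$.

\begin{thm}\label{thm2}
There exist $c,C>0$ such that $h_n\le Cn^{-c}$ for all $n\in\N$. Moreover
\[\liminf_{n\to\infty}\frac{\log h_n}{\log n}\le-d\chi .\]
\end{thm}

For $d=1$ and the predicted value $\chi=1/3$, this is the exponent obtained for the solvable model in \cite{BHS}. By invariance under shifts and shears, Theorem~\ref{thm2} also answers a version of the highways and byways problem of Hammersley and Welsh \cite{HW}.

\begin{cor}
For any unit cube $B\subset\R^{2d}$, the probability that some semi-infinite geodesic $\gamma$ on $[0,\infty)$, with any starting point and any direction, has $(\gamma(n),\dot\gamma(n))\in B$ is at most $Cn^{-c}$.
\end{cor}

An intermediate step is the following substitute for the hypothesis of power growth in \cite{Ale23}.

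\begin{prop}\label{growth}
There exists $c>0$ such that $A_n\ge cn^c$ for all $n\in\N$.
\end{prop}

\begin{remark}
The proofs also work for rewards $\phi(w)$, where $\phi$ is convex, strictly increasing and Lipschitz with $\phi(0)=0$. Only the constants in Lemma~\ref{sigma} change. Convexity is needed in Lemma~\ref{ehr}, and shear invariance is used throughout. Thus we do not treat compulsory sites, constant rewards, $\alpha\ne2$, or lattice FPP.
\end{remark}

\begin{remark}
Comparing the number of directions with the density of geodesics in each direction is a heuristic of Newman (see \cite{ADH}), carried out in \cite{BHS,Ale23}. Those papers also apply the BK inequality to fast segments of disjoint geodesics. Working at record scales is an idea of \cite{BSS23}, and Lemma~\ref{tails} is a bootstrap in the spirit of \cite{GH,BSS23}.
\end{remark}

\subsection{Organization of the paper}
Section~\ref{sec2} collects basic estimates. Proposition~\ref{growth} is proved in Section~\ref{sec3}, whose central part is the key lemma in Section~\ref{KEY}. In Section~\ref{sec4} we count geodesics and prove Theorems~\ref{thm1} and~\ref{thm2}. Constants $c,C>0$ may change from line to line. They may depend on the model and on parameters already fixed, but never on a length scale.

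\section{Proof of the basic estimates}\label{sec2}
We use three standard facts on Poisson processes, all in \cite{LP}: the multivariate Mecke formula; the Harris--FKG inequality, by which decreasing events are positively correlated; and the Poincar\'e inequality
\[\operatorname{Var}X\le Q\Big[\sum_{z\in\omega}(X(\omega)-X(\omega\setminus z))^2\Big].\]

\subsection{Existence of geodesics and non-random fluctuation}

\begin{lem}\label{sigma}
There are random variables $\Sigma_n\ge1$ with $Q[\Sigma_n]\le e^{Cn}$ such that every path $\gamma$ from $(0,0)$ to $(n,0)$ satisfies
\[R(\gamma)\le T(\gamma)+4\log\Sigma_n,\qquad E(\gamma)\le2T(\gamma)+4\log\Sigma_n.\]
\end{lem}
\begin{proof}
Let $\pi$ range over finite sets of sites with distinct times in $(0,n)$. Let $R(\pi)$ be the total reward of $\pi$, and $E(\pi)$ the cost of the polygon from $(0,0)$ through $\pi$ to $(n,0)$. Put $\Sigma_n=\sum_\pi e^{R(\pi)/2-E(\pi)/4}$. Apply the Mecke formula to sets of $k$ sites and discard the cost of the last segment. The spatial integral is $\prod_{i\le k}(4\pi\Delta_i)^{d/2}\le C^ke^n$, where $\Delta_i$ are the time increments. Hence $Q[\Sigma_n]\le e^n\sum_k(Cn)^k/k!$. Both inequalities restate $2R(\gamma)-E(\gamma)\le4\log\Sigma_n$.
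\end{proof}

Consider a path that has end points in a bounded set and is no worse than the straight line. Prolong it to the time axis at both ends. By Lemma~\ref{sigma} it stays in a bounded region, which contains finitely many sites. Hence, almost surely, geodesics exist between all points, they are polygons with corners at sites, and $T(s,x;t,y)$ is continuous in $(x,y)$. Since rewards have a density, almost surely
\begin{equation}\label{uniq}
\text{the geodesic between any two sites is unique.}
\end{equation}
The same holds if one or both sites are replaced by deterministic points. Subadditivity and Lemma~\ref{sigma} give $\mu=\inf_nQ[T_n]/n\in(-\infty,0]$.

It is convenient to maximize. For a path $\gamma$ on $[s,t]$ put
\[F(\gamma)=\mu(t-s)-T(\gamma),\qquad D(\gamma)=F(\gamma)+\frac{|\gamma(t)-\gamma(s)|^2}{t-s}.\]
Let $F(s,x;t,y)$ and $D(s,x;t,y)$ be their values on a geodesic. For $\xi=(x,y)\in\R^{2d}$ write $D_n(\xi)=D(0,x;n,y)$, and let $D_n=D_n(0)=n\mu-T_n$. Then $F$ is additive along paths, $D_n(\xi)\ge\mu n$, and $Q[D_n]\le0$.

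The \emph{slab} $[s,t]$ is the restriction of $\omega$ to these times. Slabs with disjoint interiors are independent. The law $Q$ is invariant under integer time shifts, time reversal, and the shears $(t,x)\mapsto(t,x+z+tv)$. Shears preserve $D(\gamma)$, so \emph{the field $D_n(\cdot)$ is stationary on $\R^{2d}$}.

The next lemma is a crude form of the bounds in \cite{Ale97,Zha,Nak}.

\begin{lem}\label{apriori}
$A_n\le Cn^{1-1/(d+3)}$.
\end{lem}
\begin{proof}
Let $n$ be large and let $\gamma$ be the geodesic for $T_n\le0$. Outside an event of probability $n^{-4}$, we have $R(\gamma),E(\gamma)\le Cn$, the path stays within distance $Cn$ of the axis, and all rewards in this cylinder are at most $C\log n$. Also $Q[R(\gamma)^4]\le Cn^4$. The Poincar\'e inequality bounds $\operatorname{Var}T_n$ by the expected sum of squared rewards on $\gamma$, which is thus at most $Cn\log n$.

Let $b_n=-Q[D_n]$, $\ell=\lceil n^{1-1/(d+3)}\rceil$ and $m=n-\ell$. Let $y$ be the midpoint of the geodesic for $T_{2m}$, and $z$ a nearest point of $\ell\Z^d$. Adding straight segments of duration $\ell$ to its two halves gives
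\[D_{2m}\le D(0,0;n,z)+D(2m-n,z;2m,0)+C\ell.\]
With high probability $z$ is among $C(n/\ell)^d$ fixed points. Since $(n/\ell)^{d/2}\sqrt{n\log n}\le C\ell$, Chebyshev's inequality and a union bound yield $b_{2m}\ge2b_n-C\ell$. Hence
\[\frac{b_n}n\le\frac{b_{2m}}{2m}+Cn^{-1/(d+3)}.\]
Iterate, using $2m\ge3n/2$ and $b_N/N\to0$. We get $b_n\le C\ell$, and the variance bound completes the proof.
\end{proof}

\subsection{Uniform upper bounds}
Let $Z=\max_{|\xi|\le r}D_n(\xi)$. Join the end points of a maximizing path to $(-\ell,0)$ and $(n+\ell,0)$ by geodesics. This gives
\begin{equation}\label{ext}
D(-\ell,0;n+\ell,0)\ge Z+D'+D''-\frac{r^2}{\ell}-\frac{2r^2}{n}.
\end{equation}
By stationarity, $D'$ and $D''$ are independent copies of $D_\ell$, independent of the slab $[0,n]$. For $0<\eta<1$ define
\[\Xi_\eta(n)=\sup_{\xi}\{D_n(\xi)-\eta|\xi|^2/n\}.\]

\begin{lem}\label{xi}
There is $C$, independent of $\eta$, such that for all $q>0$,
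\[Q(\Xi_\eta(n)>q)\le C\eta^{-d}\sum_{j\ge0}\max_{m\in\{n,3n\}}Q(|D_m|>2^jq/12).\]
In particular $Q(\Xi_\eta(n)>q)\le C\eta^{-d}A_{3n}/q$.
\end{lem}
\begin{proof}
Let $q_j=2^jq$. If $\Xi_\eta(n)>q$, then $D_n(\xi)>q_j$ and $|\xi|^2\le2nq_j/\eta$ for some $j$ and $\xi$. Cover this ball by $C\eta^{-d}$ balls of radius $\sqrt{nq_j}/2$. To each apply stationarity and \eqref{ext} with $\ell=n$. The second claim follows from Markov's inequality.
\end{proof}

Note that
\begin{equation}\label{parab}
F(0,0;n,y)\le\Xi_{1/2}(n)-|y|^2/(2n).
\end{equation}
Put $\Phi_n=\max_yF(0,0;n,y)$. The next lemma says that a rare gain becomes typical on a longer scale.

\begin{lem}\label{rare}
There is $C_0\ge20$ such that $Q(\Phi_n\ge C_0A_{3Nn})\le1/N$ for all $n,N\in\N$. In particular $A_n\to\infty$.
\end{lem}
\begin{proof}
Let $A=A_{3Nn}$ and suppose $Q(\Phi_n\ge q)\ge1/N$. Choose a subevent of probability $1/(2N)$ determined by the slab $[0,n]$. Let $\mathcal E_j$ be its shift by $jn$, for $0\le j<N$. On $\mathcal E_j$ there is a path from $(jn,0)$ to some $((j+1)n,y_j)$ with $F\ge q$. Given this slab, with probability at least $3/4$ both $F(0,0;jn,0)$ and $F((j+1)n,y_j;Nn,y_j)$ are at least $-8A$. The $\mathcal E_j$ are independent, so Bonferroni's inequality gives
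\[Q(\Phi_{Nn}\ge q-16A)\ge\tfrac38-\tfrac18.\]
By \eqref{parab} and Lemma~\ref{xi}, $q\le CA$. The last claim holds because $\Phi_1$ is unbounded.
\end{proof}

\subsection{Convexity and domination}
Let $G$ be a standard normal variable with distribution function $\Psi$. Ehrhard's inequality \cite{Ehr} implies that $t\mapsto\Psi^{-1}(P(X\le t))$ is concave when $X$ is a convex function of a standard Gaussian vector. Equivalently, $X$ has the law of $\psi(G)$ for a convex nondecreasing $\psi$. Its use for lower tails is from \cite{PV}.

\begin{lem}\label{ehr}
$D_n$ has the law of $\psi_n(G)$ with $\psi_n$ convex and nondecreasing. Moreover there is $c_0\in(0,1/4)$ such that, for all $n$ and $t>0$,
\[Q(D_n<-t)\le Ce^{-t/a_n},\qquad Q(D_n\le-a_n/4)\ge c_0.\]
\end{lem}
\begin{proof}
The class of such laws is closed under weak limits, since quantile functions converge. So we may keep only the sites in a large box. Divide the box, or its sections in the discrete case, into small cells of intensity $\e$. In each cell put one deterministic site with reward $(W-\log(1/\e))_+$, where the $W$ are independent standard exponential variables. As the cells shrink, the sites with positive reward converge in law to the Poisson process, at which $D_n$ is almost surely continuous.

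In the approximating model $D_n$ is a convex nondecreasing function of the rewards. Each reward is a convex function of a normal variable, because $W=-\log(1-\Psi(G))$ is. This proves the first claim.

Markov's inequality gives $|\psi_n(0)|\le2a_n$ and $\psi_n(1)\le7a_n$. By convexity $\psi_n(g)\ge-(2+9|g|)a_n$ for $g<0$, which proves the tail bound. Thus $Q[(D_n^-)^2]\le Ca_n^2$, whereas $Q[D_n^-]\ge a_n/2$ because $Q[D_n]\le0$. The Paley--Zygmund inequality gives the last bound.
\end{proof}

We also need the familiar fact that conditioning on a geodesic makes the rest of the environment poorer; compare \cite{BSS14}. Let $\mathcal E$ be an event on which a finite set $\Pi(\omega)\subset\omega$ is specified. Call it \emph{hereditary} if $\omega\in\mathcal E$ and $\Pi(\omega)\subset\omega'\subset\omega$ imply $\omega'\in\mathcal E$ and $\Pi(\omega')=\Pi(\omega)$.

\begin{lem}\label{dom}
If $\mathcal E$ is hereditary and $\mathcal B$ is decreasing, then
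\[Q(\mathcal E,\ \omega\setminus\Pi\in\mathcal B)\ge Q(\mathcal E)Q(\mathcal B).\]
\end{lem}
\begin{proof}
For a finite configuration $\pi$, the event $\mathcal E_\pi=\{\omega\cup\pi\in\mathcal E,\ \Pi(\omega\cup\pi)=\pi\}$ is decreasing in $\omega$. By the Mecke formula the left side is $\int Q(\mathcal E_\pi\cap\mathcal B)\,d\pi$, where $d\pi$ is the sum over $k$ of the $k$-th power of the intensity divided by $k!$. Likewise $Q(\mathcal E)=\int Q(\mathcal E_\pi)\,d\pi$. Apply the Harris--FKG inequality.
\end{proof}

\section{Proof of the growth of fluctuations}\label{sec3}
Fix $\chi_1=1-1/(d+4)$ and $\kappa=1/160$.

\begin{Def}
An integer $n$ is a \emph{record} if $a_n=A_n$. A record $n$ is \emph{regular} if $A_m\le(m/n)^{\chi_1}A_n$ for all $m\ge n$. For $M\ge8$, a regular $n\ge8$ is \emph{$M$-steep} if $A_{\lceil n/M\rceil}\le\kappa A_n$.
\end{Def}

For a record $n$, let $n^*$ maximize $A_m/m^{\chi_1}$ over $m\ge n$. By Lemma~\ref{apriori} it exists and
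\begin{equation}\label{star}
n^*\le(2n)^C.
\end{equation}
If $n^*>n$ then $A_{n^*-1}<A_{n^*}$. So $n^*$ is a record, and it is regular.

\subsection{Gains above the time constant}

\begin{lem}\label{gain}
For every $K>0$ there is $C_K$, independent of $M$, such that $Q(D_n\ge KA_n)\ge M^{-C_K}$ whenever $n$ is $M$-steep.
\end{lem}
\begin{proof}
Let $a=A_n$, $\ell=\lceil n/M\rceil$ and $m=n-2\ell\ge2\ell$. Fix $k$ with $4k^{\chi_1}\le k/16$. By regularity, $D_{km}\ge-ka/16$ with probability at least $3/4$. Apply \eqref{parab} and Lemma~\ref{xi} from both ends of the corresponding geodesic $\gamma$. With probability at least $1/2$ we then also have $|\gamma(jm)|^2\le Cna$ for all $j\le k$. One of the $k$ pieces of $\gamma$ has $D\ge F\ge-a/16$.

Cover the possible pairs of end points by $CM^d$ balls of radius $r=\sqrt{\kappa\ell a}$. By stationarity, $\max_{|\xi|\le r}D_m(\xi)\ge-a/16$ with probability at least $cM^{-d}$. In \eqref{ext}, each of $D',D''$ is at least $-4\kappa a$ with probability at least $3/4$. Since $10\kappa=1/16$,
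\[Q(D_n\ge-a/8)\ge cM^{-d}.\]
Thus $\psi_n(g_0)\ge-a/8$ for some $0<g_0\le C\sqrt{\log M}$. By Lemma~\ref{ehr}, $\psi_n(-g_1)\le-a/4$ for a constant $g_1>0$. Convexity gives $\psi_n(g)\ge Ka$ for $g\ge g_0+8(K+1)(g_0+g_1)$, and the claim follows.
\end{proof}

\subsection{Gates}
We now turn a gain into a bottleneck for geodesics. Fix a small numerical constant $\e>0$; how small is determined in Step 3 of the proof of Lemma~\ref{key}. Given $L\in\N$ and $u>0$, say that the slab $[0,L]$ is \emph{capped at $v$} if
\[D_L(\xi)\le v+\e u+\e|\xi|^2/L\quad\text{for all }\xi\in\R^{2d}.\]
This is a decreasing event. The slab has \emph{height $v$} if in addition $D_L\ge v-\e u$. We use the same words for time shifts.

\begin{lem}\label{height}
For every sufficiently large $K$ there is $C$ with the following property. Let $n$ be regular, $p\le1/2$, $Q(D_n\ge KA_n)\ge p$ and $L=3n$. Then for some $u\ge KA_n$, the slab $[0,L]$ has height $u$ with probability at least $p^C$, and height $0$ with probability at least $1/2$.
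\end{lem}
\begin{proof}
The claim on height $0$ holds for every $u\ge KA_n$, by Lemma~\ref{xi}, regularity and Markov's inequality.

For the other claim we use a penalized maximum, as in Ekeland's variational principle. Let $a=A_n$, let $\delta$ be a small multiple of $\e$, and put $\eta=\delta^2$. With probability at least $p/2$, we have $D_n\ge Ka$ and $\Xi_{\eta/2}(n)\le Ca/p$. On this event let $\zeta$ maximize $D_n(\xi)-\eta|\xi|^2/n$, and put $h=D_n(\zeta)$. Then
\[Ka+\eta|\zeta|^2/n\le h\le Ca/p+\eta|\zeta|^2/(2n).\]
Hence $h\le Ca/p$ and $|\zeta|^2\le Cna/p$. Using $|\xi|^2-|\zeta|^2\le\delta|\zeta|^2+2\delta^{-1}|\xi-\zeta|^2$, we also get
\[D_n(\xi)\le(1+\delta)h+2\delta|\xi-\zeta|^2/n\quad\text{for all }\xi.\]

Divide the range of $h$ into intervals $[u,u+a]$ with $u\ge Ka$, and cover the range of $\zeta$ by balls of radius $\sqrt{na}$. There are at most $Cp^{-d-1}$ choices. Take $K\ge1/\delta$. By stationarity there is a deterministic $u\ge Ka$ such that, with probability at least $cp^{d+2}$,
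\[\max_{|\xi|^2\le na}D_n(\xi)\ge u,\qquad D_n(\xi)\le u+4\delta(u+|\xi|^2/n)\quad\text{for all }\xi.\]

Now add the slabs $[-n,0]$ and $[n,2n]$. For large $K$, with conditional probability at least $1/2$, both satisfy $D\le\delta(u+|\xi|^2/n)$ everywhere, and $D',D''\ge-\delta u$ in \eqref{ext}. Then $D(-n,0;2n,0)\ge u-5\delta u$. For a path $\gamma$ with positions $x_0,\dots,x_3$ at times $-n,0,n,2n$, put
\[e=\sum_{j=1}^3\frac{|x_j-x_{j-1}|^2}n-\frac{|x_3-x_0|^2}{3n}.\]
With numerical constants $C$, we have $\sum_j|x_j|^2\le C(ne+|x_0|^2+|x_3|^2)$, and so
\[D(\gamma)\le u+C\delta\big(u+e+(|x_0|^2+|x_3|^2)/n\big)-e.\]
For small $\delta$ the slab $[-n,2n]$ therefore has height $u$.
\end{proof}

\begin{Def}
With $L,u$ as in Lemma~\ref{height}, the slab $[0,2L]$ is a \emph{gate} if
\begin{enumerate}
\item the geodesic $\pi$ from $(0,0)$ to $(2L,0)$ is unique and $F(\pi)\ge2u-2\e u$;
\item both halves of the slab are capped at $u$;
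\item after the sites of $\pi$ are deleted, both halves are capped at $0$.
\end{enumerate}
The \emph{center} of the gate is the first site of $\pi$ after time $L$.
\end{Def}

Take for $\Pi$ the sites of $\pi$. Conditions (1) and (2) define a hereditary event, which holds almost surely if both halves have height $u$. By Lemma~\ref{dom}, a gate has probability at least $p^{2C}/4$. Being a gate is again hereditary.

Suppose that a geodesic crosses a gate, and that each of its two pieces $\gamma'$ in the halves, with end points $\xi$, satisfies
\begin{equation}\label{pass}
D(\gamma')>\e u+\e|\xi|^2/L.
\end{equation}
By (3) it visits a site of $\pi$ in each half. By \eqref{uniq} it follows $\pi$ in between, so \emph{it visits the center}.

\subsection{Key lemma (A rare gain forces a larger fluctuation)}\label{KEY}
Lemma~\ref{rare} converts a gain of probability $p$ into a fluctuation of the same order on a scale $1/p$ times longer. The key lemma wins a further factor $\log(1/p)$.

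\begin{lem}\label{key}
There are $K,C,c>0$ such that, if $n$ is regular, $p\le1/2$ and $Q(D_n\ge KA_n)\ge p$, then
\[A_{n'}\ge cA_n\log(1/p)\qquad\text{for all }n'\ge p^{-C}n.\]
\end{lem}

We first describe the idea. Let $S(t)$ be the value of $F$ accumulated by a long geodesic up to time $t$. Plant two gates on this geodesic and change the height of the slab between them from $0$ to $u$. The geodesic does not change outside the gates, so a step of size about $u$ is added to $S$. This can be done at any time, at a cost polynomial in $p$. But a function with small oscillation has very few points which look like a step on many scales. The next lemma states this precisely.

\begin{lem}\label{step}
Let $k\in\N$, $h>0$ and $\mathcal I=\{1,\dots,128^k\}$. To each $S:\mathcal I\to\R$ one can assign a set $\mathcal J(S)\subset\mathcal I$ with $|\mathcal J(S)|\le2^{-k}|\mathcal I|$ such that the following holds. If $S'=S+h'1_{[i,\infty)}$ with $i\in\mathcal I$ and $h'\ge h$, and both $S$ and $S'$ have oscillation at most $kh/12$, then $i\in\mathcal J(S)\cup\mathcal J(S')$.
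\end{lem}
\begin{proof}
Subdivide $\mathcal I$ repeatedly into $128$ equal intervals, obtaining a tree of depth $k$. A child $J$ of $I$ is \emph{high} if $\max_JS>\max_IS-h/2$. It is \emph{extreme} if it is the leftmost or the rightmost high child. Let $\mathcal J(S)$ consist of the points lying in at least $k/3$ extreme intervals. Its density is at most $2^k64^{-k/3}=2^{-k}$.

Follow the $k$ steps from $\mathcal I$ down to $\{i\}$. At a step which is not high the maximum drops by at least $h/2$. So there are at most $k/6$ such steps for $S$, and likewise for $S'$. Consider a step from $I$ to $J$ which is high for both functions and is not extreme for $S$. Some child to the right of $J$ is high for $S$, so $\max_IS'>\max_IS+h/2$. No child to the left of $J$ is then high for $S'$, and $J$ is extreme for $S'$. Hence at least $2k/3$ steps are extreme for $S$ or for $S'$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{key}]
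Let $a=A_n$, take $L,u$ from Lemma~\ref{height}, and put $\Lambda=5L=15n$. For $\sigma\in\{0,1\}$, let $\mathcal E^\sigma$ be the event that a slab of length $\Lambda$ consists of a gate, a slab of length $L$ and height $\sigma u$, and another gate. We include in $\mathcal E^\sigma$ the uniqueness of the geodesic joining the axis points of the middle slab. Let $\pi$ be the concatenation of the three geodesics between axis points, and $\Pi$ its set of sites. Then $\mathcal E^\sigma$ is hereditary and $Q(\mathcal E^\sigma)\ge p^{C_1}$ for a constant $C_1\ge1$.

\medskip\noindent\emph{Step 1: choice of the length.}
Let $k$ be the least integer with $2^k>4p^{-C_1}$, and $m_0=128^k$. Sum $Q[D_{(m+1)\Lambda}-D_{(m-1)\Lambda}]$ over the $m_0$ odd integers $m\in(2m_0,4m_0)$. The sum telescopes and is at most $A_{2m_0\Lambda}\le30m_0a$. So for one such $m$, and $N=m\Lambda$,
\begin{equation}\label{tele}
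Q[D_{N+\Lambda}]-Q[D_{N-\Lambda}]\le30a.
\end{equation}
Let $\gamma$ be the geodesic from $(0,0)$ to $(N,0)$, and define
\[S(j)=F(\gamma|_{[0,(j+1)\Lambda]}),\qquad1\le j\le m_0.\]
Put $N'=\lceil40mp^{-C_1}\rceil$ and $U=C_0A_{3N'N}$. Since $3N'N\le p^{-C}n$, it suffices to prove $U>ku/72$. Assume the contrary. By Lemma~\ref{rare}, the event
\[\mathcal B=\{F(0,0;j\Lambda,y)\le U\text{ and }F(j\Lambda,y;N,0)\le U\text{ for all $y$ and }0<j<m\}\]
fails with probability at most $p^{C_1}/20$.

\medskip\noindent\emph{Step 2: planting.}
Fix $1\le i\le m_0$ and $I=[i\Lambda,(i+1)\Lambda]$. Let $\mathcal F$ be generated by the environment outside $I$. Put $f(x)=F(0,0;i\Lambda,x)$, $g(y)=F((i+1)\Lambda,y;N,0)$ and
\[H=\max_x\{f(x)+g(x)\},\qquad H'=\max_{x,y}\Big\{f(x)+g(y)-\frac{|x-y|^2}{2\Lambda}\Big\}\ge H.\]
Let $x^*$ attain $H$, and note that $H$ has the law of $D_{N-\Lambda}$. Replacing $I$ by an independent slab of length $2\Lambda$ shows that $Q[H']+Q[D_{2\Lambda}]\le Q[D_{N+\Lambda}]$. Also $Q[D_N]+Q[D_\Lambda]\le Q[D_{N+\Lambda}]$, and $D_N-H$ is bounded below by a copy of $D_\Lambda$. With \eqref{tele} and regularity, these give
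\[Q[H'-H]\le60a,\qquad Q[(D_N-H)_+]\le60a.\]
So, if $K$ is large, the following $\mathcal F$-measurable conditions hold with probability at least $9/10$:
\begin{equation}\label{outside}
H\ge-U,\qquad H'\le H+\e u,\qquad Q(D_N>H+\e u\mid\mathcal F)\le1/10.
\end{equation}

Construct $\omega^0$ and $\omega^1$ by keeping the environment outside $I$ and placing in $I$ a sample from $Q(\cdot\mid\mathcal E^\sigma)$, translated in space by $x^*$. Use the same two gates for both values of $\sigma$. The law of $\omega^\sigma$ has density at most $p^{-C_1}$ with respect to $Q$. Hence $\omega^\sigma\notin\mathcal B$ with probability at most $1/20$. Given $\mathcal F$ and \eqref{outside}, Lemma~\ref{dom} shows that
\begin{equation}\label{avoid}
D_N(\omega^\sigma\setminus\Pi)\le H+\e u
\end{equation}
with probability at least $9/10$. Therefore, with probability at least $1/2$, \eqref{outside} holds and both environments satisfy $\mathcal B$ and \eqref{avoid}. We work on this event and measure positions from $x^*$.

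\medskip\noindent\emph{Step 3: the geodesic uses both gates.}
In this step $C$ denotes numerical constants which do not depend on $\e$. Fix $\sigma$ and let $\gamma$ be the geodesic in $\omega^\sigma$. Let $x_j=\gamma(i\Lambda+jL)$ for $0\le j\le5$, and let $d_1,\dots,d_5$ be the values of $D$ on its five pieces in $I$. Put $(v_1,\dots,v_5)=(u,u,\sigma u,u,u)$, $v=\sum v_j$ and
\[e=\sum_{j=1}^5|x_j-x_{j-1}|^2/L,\qquad r=\max_j|x_j|^2/L.\]
We have $F(\pi)\ge v-5\e u$ and $|x_5-x_0|^2/(2\Lambda)\le e/2$. Thus, by \eqref{outside},
\begin{equation}\label{sand}
H+v-5\e u\le D_N\le H+\e u+\sum_jd_j-e/2.
\end{equation}
The caps give $d_j\le v_j+\e u+2\e r$. It follows that
\begin{equation}\label{near}
e\le C\e(u+r),\qquad d_j\ge v_j-C\e(u+r)\quad(1\le j\le5).
\end{equation}

We next show $r\le Cu$. By \eqref{avoid} and \eqref{sand}, $\gamma$ visits a site of $\pi$. Exchange the continuations of $\gamma|_I$ and $\pi$ at this site. We obtain a path from $x_0$ to $0$ and a path from $0$ to $x_5$, with the same total value of $F$. For any path across $I$ with an end point at $0$, its own quantities $e',r'$ satisfy $e'\ge r'/5$. The caps then bound its value by $v+5\e u+10\e r'-e'\le6u-r'/10$. Consequently
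\[-C\e(u+r)\le F(\gamma|_I)+F(\pi)\le12u-|x_0|^2/(10L).\]
Since $r\le2|x_0|^2/L+10e$, we get $r\le Cu+C\e r$. So $r\le Cu$ if $\e$ is small. Now \eqref{near} gives $d_j\ge v_j-C\e u$. For small $\e$ this implies \eqref{pass} in both gates, and $\gamma$ visits both centers.

\medskip\noindent\emph{Step 4: conclusion.}
The two environments agree before the first center and after the second. By uniqueness, their geodesics agree outside $I$. Hence
\[S(\omega^1)=S(\omega^0)+h'1_{[i,\infty)},\qquad h'=D_N(\omega^1)-D_N(\omega^0)\ge u/2,\]
where the last bound follows from \eqref{sand}, the caps and $r\le Cu$, for small $\e$. By $\mathcal B$ and $D_N\ge H\ge-U$, both functions take values in $[-2U,U]$. Their oscillation is at most $3U\le ku/24$, so Lemma~\ref{step} applies with $h=u/2$. The bound on the densities gives
\[\tfrac12\le2p^{-C_1}Q(i\in\mathcal J(S)).\]
The function $S$ does not depend on $i$. Averaging over $i$ yields $2^k\le4p^{-C_1}$, contrary to the choice of $k$.
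\end{proof}

\subsection{Iteration over scales}
\begin{proof}[Proof of Proposition~\ref{growth}]
Let $B$ be a large integer and $M=B^2$. Since $A_n\to\infty$, some regular $n\ge8$ has $A_1\le\kappa A_n$. It is $M$-steep once $B$ is large.

Let $n$ be any $M$-steep integer. By Lemmas~\ref{gain} and~\ref{key}, $A_{B^Jn}\ge cA_n\log B$, where $J\in\N$ and $c$ do not depend on $B$ or $n$. Fix $B$ so large that also $c\log B>\kappa^{-J}$ and $(2/B)^{\chi_1}\le\kappa$. Then $A_{B^jn}\le\kappa A_{B^{j+1}n}$ for some $0\le j<J$. Choose a record $n_0\in(B^jn,B^{j+1}n]$ with $A_{n_0}=A_{B^{j+1}n}$, and let $n'=n_0^*$.

We claim that $n'$ is $M$-steep. If $n'\le Bn_0$, then $\lceil n'/M\rceil\le B^jn$, which suffices. Otherwise $m=\lceil n'/B\rceil\ge n_0$, and the definition of $n_0^*$ gives
\[A_{\lceil n'/M\rceil}\le A_m\le(2/B)^{\chi_1}A_{n'}\le\kappa A_{n'}.\]

Choose $\theta\in(0,\chi_1)$ with $B^{J\theta}\le1/\kappa$. Then
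\[A_{n'}/(n')^\theta\ge A_{n_0}/n_0^\theta\ge A_n/n^\theta,\]
and $n<n'\le n^C$ by \eqref{star}. Iteration produces integers $n_1<n_2<\cdots$ with $n_{i+1}\le n_i^C$ and $A_{n_i}\ge cn_i^\theta$. Since $A_n$ is nondecreasing, the proposition follows.
\end{proof}

\section{Proof of the absence of bigeodesics}\label{sec4}
\subsection{Concentration at good scales}
We now know that $0<\chi<\chi_1$. Fix $\chi_0\in(0,\chi)$. Call $\ell$ \emph{good} if it is regular and
\[A_m\le(m/\ell)^{\chi_0}A_\ell\qquad\text{for all }m\le\ell.\]
Given $n$, let $n_0$ maximize $A_m/m^{\chi_0}$ over $m\le n$. It is a record. The integer $\ell=n_0^*$ is good: for $n_0\le m\le\ell$ use the definition of $n_0^*$, and for $m<n_0$ use that of $n_0$ as well. Thus
\begin{equation}\label{good}
\text{for every $n$ there is a good $\ell\le(2n)^C$ with }A_\ell\ge A_n/n^{\chi_0}.
\end{equation}
In particular there are infinitely many good integers.

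\begin{lem}\label{tails}
There is $B$, depending only on the model and $\chi_0$, such that the following holds. If $A_m\le bm^{\chi_0}$ for all $m\le n$, then
\[Q(|D_m|>t)\le3e^{-t/s_m},\qquad s_m=Bbm^{\chi_0},\]
for all $m\le n$ and $t>0$.
\end{lem}
\begin{proof}
Note that $b\ge A_1>0$. Fix an integer $M$ with $(6/M)^{\chi_0}\le1/48$. The constants $C_M\ge e$ below do not depend on $B\ge1$. For $m\le M^2$ the claim follows from Lemma~\ref{sigma} if $B$ is large. For larger $m$ we use induction.

Let $m'=\lceil m/M\rceil$, $s=s_{3m'}\le s_m/48$ and $\eta=1/(2M^2)$. Lemma~\ref{xi} and the induction hypothesis give $Q(\Xi_\eta(m')>q)\le C_Me^{-q/(12s)}$. If $x_0=0$, then
\[\eta\sum_{i=1}^M(|x_{i-1}|^2+|x_i|^2)\le\sum_{i=1}^M|x_i-x_{i-1}|^2.\]
So $D_{Mm'}$ is at most a sum of $M$ independent copies of $\Xi_\eta(m')$. Also $D_m\le D_{Mm'}+|\mu|M$. Taking exponential moments of order $1/(24s)$, we obtain
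\[Q(D_m>t)\le C_Me^{-t/(24s)}\le C_Me^{-2t/s_m}.\]
This is at most $e^{-t/s_m}$ for $t\ge s_m\log C_M$. For $s_m\le t\le s_m\log C_M$, Markov's inequality gives $Q(D_m>t)\le1/B\le e^{-t/s_m}$, provided $B\ge C_M$. For $t\ge s_m$ and large $B$, Lemma~\ref{ehr} gives $Q(D_m<-t)\le e^{-t/s_m}$. For $t<s_m$ the claim is trivial.
\end{proof}

If $\ell$ is good and $k\ge1$, we can take $b=k^{\chi_1-\chi_0}A_\ell/\ell^{\chi_0}$ and get
\begin{equation}\label{conc}
Q(|D_m|>tk^{\chi_1}A_\ell)\le3e^{-t/B}\qquad\text{for all }m\le k\ell,\ t>0.
\end{equation}

\subsection{Counting geodesics}
Call $(\gamma(0),\dot\gamma(0))$ the \emph{state} of a geodesic on $[-n,n]$. We will show that the geodesics with end points within distance $\sqrt{nA_\ell}$ of the axis have few different states. The straight lines with such end points fill a volume of order $A_\ell^d$ in the space of states. By shear invariance, states of geodesics must therefore be sparse.

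\begin{lem}\label{count}
There is $C_2$ such that, for every $\delta\in(0,1)$ and all sufficiently large good $\ell$,
\[h_{k\ell}\le k^{C_2}A_\ell^{-d},\qquad\text{where }k=\lceil\ell^\delta\rceil.\]
\end{lem}

We use the BK inequality for marked Poisson processes \cite{vdB} in the following form. If $\mathcal A$ is an increasing event witnessed by finite configurations, then $\omega$ contains $J$ disjoint witnesses with probability at most $Q(\mathcal A)^J$. The case of an unbounded region follows from the bounded case by monotone convergence. We also use the Ramsey bound \cite{ES}: a graph on $(s+1)^{J-1}$ vertices has a clique of size $s+1$ or an independent set of size $J$.

\begin{proof}
Let $a=A_\ell$. Fix $M\ge8$ with $32(2/M)^{\chi_0}\le c_0/4$, and put
\[\ell'=\lceil\ell/M\rceil,\qquad m=\ell-2\ell',\qquad n=km\le k\ell.\]
Since $h_n$ is nonincreasing, it suffices to bound $h_n$. No constant below depends on $\delta$.

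\medskip\noindent\emph{Step 1: many disjoint paths cannot all be fast.}
Tile $\R^d$ by cubes of side $\sqrt{\ell'a/(64d)}$. A \emph{cell} is a triple $(i,\square,\square')$. Its paths are those from $\{(i-1)m\}\times\square$ to $\{im\}\times\square'$. Let $Z$ be the supremum of $D$ over these paths. Its law does not depend on the cell.

Apply \eqref{ext} with connecting pieces of duration $\ell'$ and $r^2=\ell'a/32$. It shows that a copy of $D_\ell$ is at least $Z+D'+D''-a/16$. Since $\ell$ is good, both $D'$ and $D''$ exceed $-a/32$ with probability at least $1-c_0/2$. By Lemma~\ref{ehr},
\[(1-c_0/2)\,Q(Z\ge-a/8)\le Q(D_\ell>-a/4)\le1-c_0.\]
The same comparison and \eqref{conc} bound the upper tail of $Z$. Together,
\[Q(Z>ta)\le\min\{1-c,\ Ce^{-ct}\}\qquad(t\ge-1/8).\]

For $J\in\N$, let $Y$ be the supremum of $\min_{j\le J}D(\pi_j)$ over paths $\pi_1,\dots,\pi_J$ of the cell, no two of which share a site. By the BK inequality, $Q(Y>t)\le Q(Z>t)^J$. For all $\lambda\ge1$,
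\[\sum_{\square'}\exp\{-\lambda\operatorname{dist}(\square,\square')^2/(ma)\}\le C_3\]
with a constant $C_3$. Fix $\lambda$ with $2C_3e^{-\lambda/16}\le e^{-1}$. Then fix $J$, independently of $\ell$, so large that
\[Q[e^{\lambda Y/a}]\le e^{-\lambda/8}+\int_{-1/8}^\infty\lambda e^{\lambda t}Q(Z>ta)^Jdt\le2e^{-\lambda/8}.\]
Cells with different $i$ are independent. Given $\square_0$, Markov's inequality and a sum over $\square_1,\dots,\square_k$ show that, with probability at least $1-e^{-k}$, all such sequences satisfy
\begin{equation}\label{slow}
\sum_{i=1}^k\Big(Y(i,\square_{i-1},\square_i)-\frac{\operatorname{dist}(\square_{i-1},\square_i)^2}m\Big)<-\frac{ka}{16}.
\end{equation}

\medskip\noindent\emph{Step 2: a likely event.}
Fix $\chi_2\in(\chi_1,1)$ and let $q=k^{\chi_2}a$. Note that $q=o(n)$ by Lemma~\ref{apriori}. Let $\mathcal G$ be the event that
\begin{enumerate}
\item[(a)] $D(s,x;t,y)\le q+(|x|^2+|y|^2)/(4n)$ for all $x,y$ and all multiples $s<t$ of $m$ in $[-n,n]$;
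\item[(b)] $D(s,x;t,y)\ge-q$ for all $|x|,|y|\le n$ and $s<t$ in $\{-n,0,n\}$;
\item[(c)] \eqref{slow} and its time shift to $[-n,0]$ hold for all sequences whose first cube is within distance $n$ of the origin.
\end{enumerate}
For (a) we use Lemma~\ref{xi} with $\eta=(t-s)/(4n)$, and \eqref{conc}. For (b), let $x',y'\in\Z^d$ be nearest to $x,y$. Straight segments of unit duration give
\[D(s,x;t,y)\ge D(s+1,x';t-1,y')-C,\]
so \eqref{conc} and a union bound apply. Altogether,
\begin{equation}\label{likely}
Q(\mathcal G^c)\le n^C\exp\{-ck^{\chi_2-\chi_1}\},
\end{equation}
which decays faster than any power of $n$.

Let $W=\sqrt{na}$, and call a geodesic $\gamma$ on $[-n,n]$ \emph{central} if $|\gamma(\pm n)|\le W$. Suppose that $\mathcal G$ holds, $\gamma$ is central, and $z=\gamma(t)$ for a multiple $t$ of $m$ in $(-n,n)$. By (a) and (b),
\[-q-2a\le F(\gamma)\le2q+\frac a2+\frac{|z|^2}{2n}-\frac{2(|z|-W)_+^2}n.\]
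Hence $|z|^2\le Cnq=o(n^2)$. Since $nq\le k^2\ell a$, central geodesics use at most $P=\lceil Ck^{2d+1}\rceil$ cells in total. By (b), each half $I\in\{[-n,0],[0,n]\}$ satisfies
\begin{equation}\label{fast}
F(\gamma|_I)\ge-Cq>-ka/16.
\end{equation}

\medskip\noindent\emph{Step 3: the number of states.}
We claim that the following holds on $\mathcal G$. \emph{Let $\Gamma$ be a finite family of central geodesics, and $I$ one of the two halves. If any $t$ members of $\Gamma$ include $J$ members no two of which share a site during $I$, then $|\Gamma|\le tP$.}

To see this, consider a cell in $I$. Among the members using it, mark the $t$ whose pieces in this cell have the largest values of $D$; mark all of them if there are fewer than $t$. If $|\Gamma|>tP$, some $\gamma\in\Gamma$ is never marked. In each of its cells there are $t$ members with values at least as large as its own, and $J$ of them share no sites. So its value of $D$ in this cell is at most $Y$. By (c), $F(\gamma|_I)<-ka/16$. This contradicts \eqref{fast} and proves the claim.

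Now let $\Gamma$ be a finite family of central geodesics with distinct states. By \eqref{uniq}, two members cannot share both a site before time $0$ and a site after time $0$. Join two members by an edge if they share a site before time $0$. The members of a clique share no sites during $[0,n]$. By the claim with $t=J$, every clique has at most $JP$ members. By the Ramsey bound, any $(JP+1)^{J-1}$ members of $\Gamma$ include $J$ which share no sites during $[-n,0]$. A second application of the claim gives
\begin{equation}\label{states}
|\Gamma|\le(JP+1)^{J-1}P\le k^C.
\end{equation}

\medskip\noindent\emph{Step 4: averaging over shears.}
Let $V$ be the Lebesgue measure of the set of $(x,v)$ such that some central geodesic has its state in $(x,v)+[0,1]^{2d}$. By \eqref{states}, $V\le k^C$ on $\mathcal G$.

We need a crude bound off $\mathcal G$. Prolong central geodesics to $(\pm(n+1),0)$ and apply Lemma~\ref{sigma}. They all stay within distance $r=C\sqrt{n(n^2+\log\Sigma)}$ of the axis, where $\Sigma$ is a copy of $\Sigma_{2n+2}$. Let $X$ be the number of sites in this cylinder over $[-n,n]$. If a central geodesic visits sites on both sides of time $0$, two of these sites determine its state. Otherwise it is linear on one half, and its state has norm at most $3r$. Thus $V\le X^2+C(1+r)^{2d}$ and $Q[V^2]\le n^C$. The Cauchy--Schwarz inequality and \eqref{likely} now give $Q[V]\le k^C+1$.

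On the other hand, by Fubini's theorem and shear invariance, $Q[V]$ is the expected measure of the set
\[\big\{(x,v):\text{some geodesic $\gamma$ with state in $[0,1]^{2d}$ has }|\gamma(\pm n)+x\pm nv|\le W\big\}.\]
As soon as one geodesic on $[-n,n]$ has its state in $[0,1]^{2d}$, this set has measure at least $cW^{2d}/n^d=ca^d$. Hence $ca^dh_n\le k^C+1$, which proves the lemma.
\end{proof}

\subsection{Proof of the main results}
\begin{proof}[Proof of Theorem~\ref{thm2}]
A good $\ell$ satisfies $A_\ell\ge A_1\ell^{\chi_0}$. By Lemma~\ref{count}, for all large good $\ell$,
\begin{equation}\label{final}
h_{\lceil\ell^\delta\rceil\ell}\le C\ell^{C_2\delta-d\chi_0}.
\end{equation}
Let $\ell\to\infty$, then $\delta\downarrow0$, and then $\chi_0\uparrow\chi$. This proves the second assertion.

For the first, use Proposition~\ref{growth} to choose $\chi_0$ with $A_n\ge cn^{2\chi_0}$ for all $n$. Choose $\delta$ with $C_2\delta\le d\chi_0/2$. Given a large $N$, apply \eqref{good} with $n$ a small power of $N$. We obtain a good $\ell\le\sqrt N$ with $A_\ell\ge cN^c$, and so $\ell\ge cN^c$ by Lemma~\ref{apriori}. By \eqref{final} and monotonicity,
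\[h_N\le C\ell^{-d\chi_0/2}\le CN^{-c}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
By shear invariance, the probability that some bigeodesic has its state in a given unit cube is at most $h_n$ for every $n$. It is zero by Theorem~\ref{thm2}. Countably many unit cubes cover $\R^{2d}$.
\end{proof}

\end{document}
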